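\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Mass}{\mathbb M}
\newcommand{\Haus}{\mathcal H}
\newcommand{\En}{\mathcal E}
\newcommand{\Dev}{\mathcal D}
\newcommand{\Cyl}{\mathcal U}
\newcommand{\bC}{\mathbf C}
\newcommand{\eu}{g_{\mathrm e}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Optimal generic regularity of area-minimizing cycles mod 2}
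\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a generic smooth Riemannian metric, every area-minimizing cycle mod $2$ of dimension $m\ge3$, in any codimension, is a smooth submanifold outside a set of Hausdorff dimension at most $m-3$. This gains one dimension over Federer's bound, which is sharp for general metrics, and it is optimal by examples of Liu. The conclusion holds for all local minimizers at once, and the metric can be taken generic within any conformal class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and historical background}

Every integral or mod $2$ homology class of dimension $m$ in a closed Riemannian $(m+n)$-manifold contains a cycle of least area \cite{FF,Fl}. Its singular set has dimension at most $m-2$, by Federer \cite{Fe70} for coefficients mod $2$ and by Almgren \cite{Alm} for integer coefficients. Simon \cite{Si} proved that in the first case it is rectifiable. The bound $m-2$ is attained as soon as $n\ge2$.

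Topology alone forces much smaller singular sets. Almgren, Browder, Caldini and De~Lellis \cite{ABCD} approximate any integral cycle by cycles which are smooth outside codimension $5$. Caldini \cite{Ca} does the same mod $2$, with codimension $n+1$. So singularities of codimension two are never needed in order to come close to the least area. These approximations are not minimizers, however, and they do not tell us whether such singularities of actual minimizers are accidental. The following question is due to White \cite[Problem 5.16]{Br}; see \cite{Liu2} for related questions of Yau.

\begin{question}
Can the singularities of an area-minimizing cycle be removed by a generic perturbation of the metric?
\end{question}

The answer is yes for $m=2$ \cite{Wh19}, and for integral hypersurfaces with $m\le10$ \cite{HS85,Sm,CMS,CMSW}. The persistence of isolated conical singularities of minimal submanifolds is studied in \cite{CLW1,CLW2}. In general the answer is no, as Liu showed \cite{Liu1,Liu2}. In particular, for all $m\ge3$ and $n\ge2$ he found open sets of metrics in which the minimizers mod $2$ have singular sets of dimension at least $m-3$. What remains is the quantitative problem.

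\begin{question}\label{q:2}
How large is the singular set of an area-minimizing cycle in a generic metric?
\end{question}

For $m\ge3$ and $n\ge2$ no upper bound better than $m-2$ seems to have been known, for either choice of coefficients. We settle Question \ref{q:2} in this range for coefficients mod $2$.

\begin{thm}[Optimal generic regularity]\label{t:1}
Let $m\ge3$, $n\ge1$, and let $\mathcal M$ be a closed smooth manifold of dimension $m+n$. There is a set $\mathcal G$ of smooth Riemannian metrics on $\mathcal M$ with the following properties.
\begin{enumerate}
\item In the $C^\infty$ topology, $\mathcal G$ is residual in the space of all metrics, and its intersection with each conformal class is residual in that class.
\item If $g\in\mathcal G$ and $T$ is an $m$-dimensional chain mod $2$ which is locally $g$-area-minimizing, without boundary, in some open subset of $\mathcal M$, then $\dim_{\Haus}\Sing T\le m-3$.
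\end{enumerate}
\end{thm}

\begin{remark}
The number $m-3$ cannot be lowered for any $m\ge3$ and $n\ge2$, see Section \ref{s:opt}. We do not treat integer coefficients, for which Question \ref{q:2} remains open.
\end{remark}

\subsection{Consequences of the main theorem}

Together with \cite{Liu2}, the theorem identifies the largest dimension of a singular set that can persist under perturbation.

\begin{thm}[Generic dimension]\label{t:dim}
Let $m\ge3$, $n\ge2$, and let $\tau\in H_m(\mathcal M,\mathbb Z_2)$ be a nonzero class with a smooth embedded representative. Then $m-3$ is the least number $s$ such that, for a residual set of metrics, all minimizers in $\tau$ have singular set of dimension at most $s$.
\end{thm}

We also obtain a counterpart of the approximation theorems of \cite{ABCD,Ca} in which the approximating cycles are themselves minimizers.

\begin{thm}[Approximation by minimizers]
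Let $m\ge3$ and let $T$ minimize $g$-area in $\tau\in H_m(\mathcal M,\mathbb Z_2)$. There are metrics $g_j$ conformal to $g$, and $g_j$-minimizers $T_j\in\tau$, such that $g_j\to g$ smoothly, $T_j\to T$ in the flat norm, the masses converge, and $\dim_{\Haus}\Sing T_j\le m-3$.
\end{thm}

Indeed, let $\psi\ge0$ be smooth and vanish exactly on $\spt T$. A minimizer for $(1+\varepsilon\psi)g$ is supported in $\spt T$ and has the mass of $T$, so it equals $T$. Now approximate $(1+\varepsilon\psi)g$ by conformal metrics in $\mathcal G$, and let $\varepsilon\to0$.

\subsection{Overview of the proof}

By Morgan \cite{Mo}, the only singularities that can fill more than $m-3$ dimensions are modelled on a union $\bC$ of planes meeting orthogonally along $\R^{m-2}$. A perturbation should destroy the orthogonality. The difficulty is that $T$ need not be a union of smooth sheets: the singular set may have gaps at all scales, where the sheets are joined by thin necks $\{zz'=a\}$. Moreover, a perturbation which is small in $C^k$ is felt at scale $r$ only at order $r^k$. So we must compare $T$ with curved copies of $\bC$, to arbitrarily high order.

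Let $E$ be the distance of $T$ from such a curved model, and suppose that the singular set has definite $s$-dimensional content for some $s>m-3$. Proposition \ref{p:A} says that the sheets, divided by $E$, converge to functions which satisfy the linearized conditions of intersection and orthogonality on a set of positive $\Haus^s$-measure. Proposition \ref{p:B} says that no part of $E$ is lost in the necks. This is the heart of the matter, since necks of size $a$ contribute $|a|^2\log(1/|a|)$ to $E^2$ and are invisible in the limit of the sheets. We show that the rescaled neck parameters converge to an energy minimizing map from $\R^{m-2}$ into a cone. This map vanishes on a set of dimension larger than $m-3$, so it is zero.

We then multiply the metric by a conformal factor given by a lacunary series of class $C^{k-1}$. The two propositions force $E$ to decay faster than any power of $r$, while the lacunary series keeps it above $r^k$. This bounds the singular set, and a Baire argument passes to smooth metrics.

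The blow-up scheme and the use of the monotonicity formula in Lemma \ref{l:HS} follow Simon \cite{Si} and Hardt--Simon \cite{HS79}, who work with exact cones. We also use the projection inequality for orthogonal planes (cf.\ \cite{Mo}), a covering in the style of Cheeger--Naber \cite{CN}, the interpolation of Luckhaus \cite{Lu}, the frequency function \cite{Alm,GS}, and Allard's strong constancy lemma \cite{Al86}. A generic statement about all local solutions at once is proved for totally geodesic submanifolds in \cite{MW}.

Section \ref{s:not} fixes notation and Section \ref{s:charts} constructs charts adapted to a curved model. The two propositions are proved in Section \ref{s:GMT}, Theorem \ref{t:1} in Section \ref{s:proof}, and Theorem \ref{t:dim} in Section \ref{s:opt}.

\section{Notation and preliminary results}\label{s:not}

\subsection{Area-minimizing chains mod 2}

A \emph{chain} is a rectifiable flat chain mod $2$ \cite{Fl,Fe69}. In coordinates, $\Mass(S)$ and $\|S\|$ are its mass and area measure in the Euclidean metric $\eu$. A chain $T$ is \emph{$g$-minimizing} in a ball if it has no boundary there and adding a compactly supported cycle does not decrease its $g$-mass. Put $\ell=m-2$. We use the following standard facts, for metrics of class $C^3$ \cite{Al72,Fe70,Mo,Si}.
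\begin{itemize}
\item[(F1)] Minimizers are stationary. Their density is upper semicontinuous, also along convergent sequences, and equals $1$ exactly at the regular points.
\item[(F2)] Minimizers of bounded mass, for a convergent sequence of metrics, subconverge to a minimizer, as chains and as varifolds. The supports converge, and the convergence is graphical near regular points of the limit.
\item[(F3)] Outside a set of dimension at most $m-3$, each singular point has a tangent cone which is invariant along an $\ell$-plane. A singular minimizing cone with this invariance is the product of the $\ell$-plane with a union of $Q\ge2$ mutually orthogonal $2$-planes.
\end{itemize}
We fix $Q$, and let $Z(T)$ be the set of points at which some tangent cone is of this form with $Q$ planes. Constants, including those implicit in $\lesssim$, may depend on $m$, $n$ and a bound for the mass ratios.

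The Hausdorff content $\Haus^s_\infty$ is upper semicontinuous under Hausdorff convergence of compact sets. A set of positive $\Haus^s$-measure contains a point where its upper $\Haus^s_\infty$-density is positive \cite[2.10.19]{Fe69}.

\subsection{Orthogonal planes}

Write $q=(y,x)\in\R^\ell\times\R^{n+2}$. Fix an orthogonal splitting $\R^{n+2}=P_0\oplus P_1\oplus\dots\oplus P_Q$ with $\dim P_i=2$ for $i\ge1$, and let $z_i$ be the component of $x$ in $P_i$. From now on $i,i'\in\{1,\dots,Q\}$, and $P_i^\perp$ is the complement in $\R^{n+2}$. Set
\[
\Gamma=\{x=0\},\qquad \Sigma_i=\R^\ell\times P_i,\qquad \bC_0=\sum_iP_i,\qquad \bC=\sum_i\Sigma_i .
\]
The $\Sigma_i$ are the \emph{sheets}. For an $m$-plane $\pi$, let $J_0(\pi)$ and $J_i(\pi)$ be the Jacobians on $\pi$ of the maps $y$ and $(y,z_i)$, and define
\[
d=\Big(\sum_i|x-z_i|^{-2}\Big)^{-1/2},\qquad w=\min_i\big(|x-z_i|+|x|\,|\pi-\Sigma_i|\big),\qquad \alpha=1-\sum_iJ_i .
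\]
Thus $d$ is comparable to the distance from $\bC$, and $d^2\in C^{1,1}$. On a chain, $\pi$ is the tangent plane and $\perp$ denotes the normal part.

If $J_0>0$, let $A_0,A_i$ be the restrictions of $z_0,z_i$ to the $2$-plane $\pi_0=\pi\cap\{y=0\}$, and let $\sigma_i\ge\sigma_i'$ be the singular values of $A_i$. Then $J_i=J_0\sigma_i\sigma_i'$ and $|A_0|^2+\sum|A_i|^2=2$, so
\begin{equation}\label{e:alpha}
\alpha=(1-J_0)+\tfrac12J_0\Big(|A_0|^2+\sum_i(\sigma_i-\sigma_i')^2\Big)\ge0 .
\end{equation}
We have $|e^\perp|^2\lesssim1-J_0$ for unit vectors $e\in\Gamma$. Also $|x^\perp|\lesssim w$ and $J_i|x-z_i|^2\lesssim w^2$. If $\pi$ is the graph of a small linear map $(B_y,B_z):\Sigma_i\to P_i^\perp$, then \eqref{e:alpha} gives
\begin{equation}\label{e:graph}
\alpha\gtrsim|B_y|^2+\dist^2(B_z,\mathcal K).
\end{equation}
Here $\mathcal K$ is the set of maps whose $P_0$-component is zero and each of whose other components is conformal or anticonformal.

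\subsection{Tame chains}

Let $\Omega$ be a $k$-dimensional domain or polyhedral manifold, and let $h\le2$. An \emph{$h$-tame chain over $\Omega$} is a $(k+2)$-chain $S$ in $\Omega\times\R^{n+2}$ which has boundary only over $\partial\Omega$ and equals $\Omega\times\bC_0$ for $|x|\ge h$. The functions $w,\alpha,J_i$ make sense for any $k$. For $\Omega'\subset\Omega$ put
\[
\En(S;\Omega')=\|S\|(\Omega'\times B_h)-Q\pi h^2\Haus^k(\Omega'),\qquad \Dev(S)=\int w^2\,d\|S\|,
\]
and $\En(S)=\En(S;\Omega)$. By the constancy theorem, the number $N_i$ of preimages in $S$ under $(y,z_i)$ is odd almost everywhere. So, if $S_y$ is the slice over $y$,
\[
\En(S)=\int\alpha\,d\|S\|+\sum_i\int(N_i-1)=\int(1-J_0)\,d\|S\|+\int_\Omega\En(S_y)\,dy,
\]
and all these terms are nonnegative. By the coarea formula, the integrals of $\En$ and $\Dev$ over the slices above a family of parallel planes are $\lesssim\En(S)$ and $\lesssim\Dev(S)$. A piecewise smooth bi-Lipschitz change of $y$ changes both quantities by bounded factors.

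\begin{lem}\label{l:tame}
\textup{(a)} If $\lambda:\Omega\to[0,1]$ is Lipschitz, the tame chain $\lambda S$ with slices $\lambda(y)S_y$, understood as $\bC_0$ where $\lambda=0$, satisfies
\[
\En(\lambda S)\lesssim\En(S;\{\lambda>0\})+\int|\nabla\lambda|^2w^2\,d\|S\|,\qquad \Dev(\lambda S)\lesssim\Dev(S)+\En(\lambda S).
\]
\textup{(b)} Let $\sigma$ be a $k$-cube of side $h$, with $k\ge3$. An $h$-tame cycle $S$ over $\partial\sigma$ bounds an $h$-tame chain $S'$ over $\sigma$ with $\En(S')\lesssim h\,\En(S)$ and $\Dev(S')\lesssim h(\Dev+\En)(S)$.

\noindent\textup{(c)} If the $S_y$ are smooth surfaces whose normal velocities $X_1,\dots,X_k$ span at most two dimensions at each point, then $\En(S)\le\int_\Omega\big(\En(S_y)+\frac12\int_{S_y}\sum|X_a|^2\big)dy$.
\end{lem}

\begin{proof}
(a) Where $J_0\ge\frac12$, the plane $\pi$ is spanned by $\pi_0$ and vectors $e_a+X_a$ with $X_a\perp\pi_0$ and $|X_a|^2\lesssim1-J_0$. The map $(y,\lambda x)$ replaces $X_a$ by $\lambda X_a+(\partial_a\lambda)x$. So its Jacobian is at most $\lambda^2J_0+C(1-J_0)+C|\nabla\lambda|^2w^2$. Where $J_0<\frac12$ we have $w\gtrsim|x|$ and the same bound holds. Integration gives the first estimate. The second holds because the slices are only rescaled.

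(b) Center $\sigma$ at $0$. Contract the compact cycle $S+\partial\sigma\times\bC_0$ by the homotopy $(ty,x)$ and then by $(0,tx)$, and add $\sigma\times\bC_0$. Write the unit tangent multivector of $S$ as $\tau_0+\tau_1+\tau_2$, where no, one, or at least two $y$-directions are missing. Then $|\tau_0|=J_0$ and $|\tau_1|^2+|\tau_2|\lesssim1-J_0$. The Jacobian of the first homotopy is at most $\frac h2t^{k-1}J_0+Ch(t^{k-3}|\tau_1|^2+|\tau_2|)$ if $J_0\ge\frac12$, and at most $Ch$ otherwise. It multiplies $w^2$ by at most $Ct^{-2}$. The Jacobian of the second homotopy is $\lesssim h|\tau_2|$, because $k-1\ge2$.

(c) If $G\ge0$ has rank at most two, then $\det(I+G)^{1/2}\le1+\frac12\tr G$.
\end{proof}

\section{Charts adapted to a curved model}\label{s:charts}

Let $g$ be a metric on a large ball $B_R\subset\R^{m+n}$. Let $H_i$ be the $g$-mean curvature of $\Sigma_i$. For $e\in P_i$ and $e'\in P_{i'}$ with $i\ne i'$, let $\theta(y)(e,e')$ be the $g$-product at $(y,0)$ of the components of $e$ and $e'$ which are $g$-normal to $\Gamma$. We regard $\theta(y)$ as a symmetric matrix whose other blocks are zero. The \emph{residual} of $g$ is
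\[
\Res(g)=\|\theta\|_{C^3}+\sum_i\|H_i\|_{C^3}.
\]

\begin{lem}\label{l:normal}
Suppose $\|g-\eu\|_{C^{10}}\le\kappa$ and $\Res(g)\le\mu\le\kappa$, with $\kappa$ small. There is a chart $\Phi=\Xi\circ\Psi$ on $B_{R/2}$, with $\Xi(0)=\Psi(0)=0$, which has the following properties.
\begin{enumerate}
\item $\Psi$ preserves each sheet and $\|\Psi-\mathrm{id}\|_{C^{1,1}}\lesssim\kappa$. Also $\|\Xi-\mathrm{id}\|_{C^3}\lesssim\mu$, and $\Xi(y,x)=(y,x-\frac12\theta(y)x)+O(\kappa\mu)$.
\item The metric $\hat g=\Phi^*g$ equals $\eu$ at $0$ and satisfies $|\nabla^a\hat g|\lesssim\kappa|x|^{1-a}$ for $a=1,2,3$. The $\hat g$-mean curvature of the sheets is $O(\mu)$ in $C^1$.
\item Let $F(q,\pi)$ be the ratio of $\hat g$-area to Euclidean area on $\pi$, and $\varrho_i=F((y,z_i),\Sigma_i)$. Then
\begin{equation}\label{e:comp}
\Big|F-\sum_i\varrho_iJ_i-\alpha\Big|\lesssim\kappa(\alpha+w^2)+\mu w .
\end{equation}
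\end{enumerate}
The rescaled metric $\hat g(\rho\,\cdot)$ satisfies \textup{(2)} and \textup{(3)} with $\rho\kappa,\rho\mu$ in place of $\kappa,\mu$.
\end{lem}

We call $\Phi$ a \emph{normal chart}.

\begin{proof}
\textbf{Step 1. Order zero.} A sheet preserving map $(y,x)\mapsto(Ly+B(y)x,A(y)x)$ makes $g_{yy}(0)$ Euclidean and gives, along $\Gamma$, $g_{yx}=0$ and $g_{xx}=G(y)=I+\theta+O(\kappa\mu)$. Compose it with $(y,G^{-1/2}x)$. The conjugate of the second map by the first is $\Xi$. Now $g=g^0:=\gamma(y)\oplus\eu$ along $\Gamma$, and the mean curvature of the sheets is still $O(\mu)$. The remaining changes preserve the sheets.

\textbf{Step 2. Order one.} Let $t_{abc}x^c$ be the linear term of the entry $g_{ab}$ of $g_{xx}$. The substitution $x^a\mapsto x^a+\frac12s^a_{bc}(y)x^bx^c$ adds $s^a_{bc}+s^b_{ac}$ to $t_{abc}$. These equations decouple over unordered triples of indices, and can be solved so as to cancel $t$. Preservation of the sheets only requires $s^a_{bc}=0$ when $b,c$ belong to some $P_i$ and $a$ does not. For such a triple we can still cancel $t_{abc}$ and $t_{acb}$, and only $t_{bca}$ remains. So the linear term of $g_{xx}$ becomes $\sum a_i$, where $a_i$ is a symmetric form on $P_i$ depending linearly on $x-z_i$.

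\textbf{Step 3. A shear.} Along $\Sigma_i$, let $b_i(y,z_i):P_i^\perp\to\Sigma_i$ be the $g$-orthogonal projection. Its $y$-component is $O(\kappa|z_i|)$, and its $z_i$-component is $O(\kappa|z_i|^2)$. Choose $0$-homogeneous cutoffs $\chi_i(x)$, equal to $1$ near $P_i$, with disjoint supports on the unit sphere. Compose with $q\mapsto q-\sum\chi_i\,b_i(y,z_i)(x-z_i)$. Then $P_i^\perp$ is $\hat g$-normal to $\Sigma_i$ along $\Sigma_i$.

Write $\hat g=g^0+g^1+g^2$, where $g^1$ consists of the linear term of the $yy$-block, of $\sum a_i$, and of the whole $yx$-block. Then $|\nabla_x^ag^1|\lesssim\kappa|x|^{1-a}$ and $|\nabla_x^ag^2|\lesssim\kappa|x|^{2-a}$, and (1) and (2) hold.

\textbf{Step 4. The area integrand.} By the orthogonality of Step 3, the derivative of $F(\cdot,\Sigma_i)$ on $\Sigma_i$ in a direction $e\in P_i^\perp$ is $-\varrho_i\,\hat g(H_i,e)$. Hence $|F(q,\Sigma_i)-\varrho_i|\lesssim\mu|x-z_i|+\kappa|x-z_i|^2$. It is therefore enough to prove
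\[
\Big|F(q,\pi)-\sum_iJ_iF(q,\Sigma_i)-\alpha\Big|\lesssim\kappa(\alpha+w^2),
\]
and we may assume that $\alpha$ is small. Write $F=F^0+F^1+F^2$, where $F^0$ belongs to $g^0$ and $F^1=\frac12F^0\tr_\pi g^1$, with the trace taken in $g^0$.

We have $F^0=\sqrt{\det\gamma}+O(\kappa\alpha)$, so $F^0$ and $-\alpha$ together contribute $O(\kappa\alpha)$. So does the $yy$-block of $g^1$. Let $i$ attain the minimum in $w$. An entry $g_{y^ax^b}$ contributes at most $C|g_{y^ax^b}|\,|\nabla^\perp y^a|\,|\nabla^\perp x^b|$. If $b$ belongs to $P_i$, then $|\nabla^\perp x^b|\lesssim|\pi-\Sigma_i|$. If not, then $|g_{y^ax^b}|\lesssim\kappa|x-z_i|$. In both cases we get $O(\kappa w\sqrt\alpha)$. For any $i'$, the form $a_{i'}$ contributes
\[
O\big(|a_{i'}|\,\big|A_{i'}A_{i'}^T-\sigma_{i'}\sigma'_{i'}I\big|+\kappa\alpha\big)=O\big(\kappa|x-z_{i'}|\,|A_{i'}|\sqrt\alpha+\kappa\alpha\big)=O(\kappa w\sqrt\alpha+\kappa\alpha).
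\]

Finally, $F^2$ and its $\pi$-derivatives are $O(\kappa|x|^2)$, with the corresponding bounds for $x$-derivatives. This suffices if $w\ge c|x|$. Otherwise we use that $\nabla_\pi F^2(q,\Sigma_i)$ vanishes on $\Sigma_i$, because the orthogonality of Step 3 holds for each of $\hat g,g^0,g^1$. The contribution of $F^2$ is then $O(\kappa|x||x-z_i||\pi-\Sigma_i|+\kappa|x|^2|\pi-\Sigma_i|^2)=O(\kappa w^2)$. Since $\gamma(0)=\eu$, all the bounds we have used rescale as claimed.
\end{proof}

Let $\Cyl_r=\{|y|<r,\ |x|<3\}$. Fix a cutoff $\zeta$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. If $T$ consists, away from $\Gamma$, of the graphs of functions $u_i:\Sigma_i\to P_i^\perp$, its \emph{truncation} $T^h$ is the $h$-tame chain obtained by replacing $u_i$ with $\zeta(|z_i|/h)u_i$.

\begin{lem}\label{l:energy}
Let $\hat g$ be as in Lemma \ref{l:normal}, possibly rescaled, with small parameters $\kappa,\mu$. Let $T$ be $\hat g$-minimizing in $B_{10}$ and sufficiently close to $\bC$. Put $b^2=\mu^2+\int_{B_{10}}d^2\,d\|T\|$.
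\begin{enumerate}
\item[(a)] In $B_8\cap\{|x|\ge h/4\}$, $T$ consists of $Q$ graphs whose $C^2$ norm $b_h$ satisfies $b_h\lesssim_hb$.
\item[(b)] $\int_{\Cyl_3}(\alpha+w^2)\,d\|T\|+\En(T^2;B_3^\ell)\lesssim b^2$.
\item[(c)] If $S+T$ is a cycle with compact support in $\Cyl_3$, then, with $\Mass$ and $\Dev$ computed in $\Cyl_3$,
\[
\Mass(T)\le\Mass(S)+C\kappa(b^2+\Dev(S))+C\mu(b+\Dev(S)^{1/2}).
\]
\item[(d)] If $S$ is $h$-tame over $B_3^\ell$ and equals $T^h$ near $|y|=3$, then
\[
\En(T^h;B_3^\ell)\le\En(S)+C_h\kappa(b^2+\Dev(S))+C_h(\mu+b_h)(b+\Dev(S)^{1/2}).
\]
\item[(e)] If $\varphi\in C_c^\infty(B_2)$ is a smooth function of $|q|^2$, then $|\int\varphi\,d\|T\|-\int\varphi\,d\|\bC\||\lesssim_\varphi b^2$.
\end{enumerate}
\end{lem}

Closeness to $\bC$ is automatic if $b$ is small and $T$ has a point of density $Q$ in $B_2$. Indeed, a limit of such chains is a union of sheets by the constancy theorem, and all sheets occur by (F1).

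\begin{proof}
Part (a) follows from (F2) and Schauder estimates, since $u_i$ solves a linear elliptic system with right hand side $H_i$. Next cover $\Cyl_5$ by balls of radius comparable to $|x|$. If the scaled $L^2$ norm of $d$ on the doubled ball is small, the same argument bounds $w^2$ by the mean of $d^2+\mu^2$. Otherwise $w^2\lesssim|x|^2$ is bounded by that mean trivially. So $\int_{\Cyl_5}w^2\,d\|T\|\lesssim b^2$.

Let $3\le r\le5$, and let $S+T$ be a cycle with compact support in $\Cyl_r$. The excess $\Delta(S)=\|S\|(\Cyl_r)-\|\bC\|(\Cyl_r)$ equals $\int\alpha\,d\|S\|+\sum\int(N_i-1)$. The parity of $N_i$ is determined by the boundary. So $N_i$ is odd except where $|z_i|\lesssim b$ or $3-|z_i|\lesssim b^2$, and hence
\begin{equation}\label{e:folds}
\int\alpha\,d\|S\|+\sum_i\int|N_i-1|\le\Delta(S)+Cb^2 .
\end{equation}
Integrate \eqref{e:comp} over $S$ and over $T$, and use \eqref{e:folds}, $|\varrho_i-1|\lesssim\kappa$ and the minimality of $T$. We get
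\begin{equation}\label{e:am}
\Delta(T)\le\Delta(S)+C\kappa(|\Delta(T)|+b^2+\Dev(S))+C\mu(b+\Dev(S)^{1/2})
\end{equation}
if $\Delta(S)\le\Delta(T)$. Otherwise \eqref{e:am} is trivial.

The map $q\mapsto q+\sum\chi_i(x)(1-\zeta(|z_i|/h))u_i(y,z_i)$ takes $T^h$ to $T$. Its Jacobian on any plane is $1+O_h(b_hw+b_h^2)$. Applying it to tame competitors turns \eqref{e:am} into the inequality (d) over $B_r^\ell$, with the additional term $C_h\kappa\En(T^h;B_r^\ell)$ on the right.

Put $e(r)=\En(T^2;B_r^\ell)$. For $3\le r<r'\le5$ take the competitor $\lambda T^2$, with $\lambda=0$ on $B_r^\ell$ and $\lambda=1$ near $\partial B_{r'}^\ell$. Lemma \ref{l:tame}(a) gives $e(r')\le C(e(r')-e(r))+Cb^2(r'-r)^{-2}$. Hole filling and the usual iteration yield $e(3)\lesssim b^2$. This proves (b), (c) and (d). For (e), write $1=\alpha+\sum J_i$, and use \eqref{e:folds} and $|\varphi(q)-\varphi(y,z_i)|\lesssim|x-z_i|^2$.
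\end{proof}

\section{Tools from geometric measure theory}\label{s:GMT}

The two propositions of this section concern the following situation.

\begin{assumption}\label{a:1}
Let $R\ge10^4$, $\ell-1<s<\ell$, $\varepsilon>0$ and $E_j\to0$. The metrics $g_j$ converge to $\eu$ in $C^{10}(B_R)$, the chains $T_j$ are $g_j$-minimizing in $B_R$ with bounded mass, and
\[
\Res(g_j)\lesssim E_j,\qquad \int_{B_R}d^2\,d\|T_j\|\lesssim E_j^2,\qquad \Haus^s_\infty(Z(T_j)\cap B_2)\ge\varepsilon .
\]
\end{assumption}

We usually omit $j$ and pass to subsequences freely. We have $T_j\to\bC$. By (F2), on compact subsets of $B_R$ the part of $T_j$ in $\{|x|\ge E^{1/(m+3)}\}$ consists of graphs $u_i$ over the sheets. We may assume that
\[
u_i/E\to v_i\ \text{ on }\Sigma_i\setminus\Gamma,\qquad H_i/E\to h_i,\qquad \theta/E\to\theta_\infty .
\]

\begin{pro}\label{p:A}
Each $v_i$ extends across $\Gamma$ to a solution of $\Delta v_i+h_i=0$. There is a compact set $Y\subset\bar B_2^\ell$ with $\Haus^s(Y)>0$ such that, for each $y\in Y$:
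\begin{enumerate}
\item[(a)] there is $\xi\in\R^{n+2}$ whose projection on $P_i^\perp$ is $v_i(y,0)$ for every $i$;
\item[(b)] $\partial_ev_i\cdot e'+\partial_{e'}v_{i'}\cdot e+\theta_\infty(e,e')=0$ at $(y,0)$, whenever $e\in P_i$, $e'\in P_{i'}$ and $i\ne i'$;
\item[(c)] $\limsup_jE^{-2}\int_{B_\rho(y,0)}d^2\,d\|T_j\|\lesssim\rho^m$ for $\rho\le1$.
\end{enumerate}
\end{pro}

\begin{pro}\label{p:B}
If moreover $\Res(g_j)=o(E_j)$ and all $v_i$ vanish, then $\int_{B_2}d^2\,d\|T_j\|=o(E_j^2)$.
\end{pro}

\subsection{Proof of Proposition \ref{p:A}}

Let $p=(y,\xi)\in Z(T)\cap B_2$. By (F1), $\xi\to0$ uniformly as $j\to\infty$. The metric $g(p+\cdot)$ has residual $\lesssim E+\kappa|\xi|$, where $\kappa\to0$. Let $\Phi_p$ be its normal chart, centered at $p$. In this chart let $S_r$ be the cone over $\partial(T\res B_r)$, and define
\begin{align*}
I_p(\rho)&=\rho^{-m-2}\int\zeta(|q|/\rho)\,d^2\,d\|T\|_{\hat g},\qquad \err(r)=mr^{-m}\big(\|T\|(B_r)-\Mass(S_r)\big)_+,\\
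W_p(\rho)&=\rho^{-m}\|T\|(B_\rho)-\|\bC\|(B_1)+\int_0^\rho\err(r)\frac{dr}r .
\end{align*}
Since $\hat g(0)=\eu$, we have $\err(r)\lesssim\kappa r$ and $W_p(0+)=0$. The usual proof of monotonicity gives
\begin{equation}\label{e:mono}
W_p(\rho)-W_p(\sigma)\ge\frac12\int_{B_\rho\setminus B_\sigma}\frac{|q^\perp|^2}{|q|^{m+2}}\,d\|T\| .
\end{equation}
Test stationarity with $\zeta(|q|/\rho)\,d^2q$. Using $q\cdot\nabla d^2=2d^2$ and \eqref{e:mono}, we obtain
\begin{equation}\label{e:ode}
|\rho I_p'|\lesssim(I_pW_p)^{1/2}+W_p+\rho I_p .
\end{equation}
This also holds if $d$ is defined from a rotated copy of $\bC$. In particular, on an interval where $W_p(\rho)\le\Lambda\rho^\beta E^2$, the function $G=(I_p+\Lambda\rho^\beta E^2)^{1/2}$ satisfies
\begin{equation}\label{e:ode2}
|\rho G'|\lesssim\Lambda^{1/2}\rho^{\beta/2}E+\rho G .
\end{equation}
The next lemma does not use the lower bound on the content.

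\begin{lem}\label{l:HS}
For large $j$ we have $|\xi|\lesssim E$ and $W_p(10)\lesssim E^2$. For $\rho\le10$,
\[
I_p(\rho)\lesssim\rho^{-1/4}E^2,\qquad\int_0^\rho\err(r)\frac{dr}r\lesssim\rho^{3/4}E^2 .
\]
\end{lem}

\begin{proof}
Put $E_p=E+|\xi|$. Along a ray of $S_r$, the function $w$ is at most a constant times its value for $T$ at the end of the ray. So Lemma \ref{l:energy}(b,c) at scale $\rho$ and the coarea formula give
\[
\int_{\rho/2}^\rho\err(r)\frac{dr}r\lesssim\rho\big(\kappa I_p(20\rho)+E_pI_p(20\rho)^{1/2}+E_p^2\big)
\]
when $I_p(20\rho)$ is small. When it is not small, the same follows from $\err(r)\lesssim\kappa r$.

Let $X=\sup_{\rho\le400}\rho^{1/4}I_p(\rho)<\infty$. By Lemma \ref{l:energy}(e) at scale $10$ and \eqref{e:mono}, $W_p(10)\lesssim E_p^2+\kappa X+E_pX^{1/2}$. By \eqref{e:ode}, $|\rho I_p'|\le(\frac14+C\rho)I_p+CW_p$, so $X\lesssim E_p^2+W_p(10)$. Hence $X+W_p(10)\lesssim E_p^2$.

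It remains to bound $\xi$. At a fixed small scale $\rho$, the $i$-th graph of $T$ is within $C_\rho E$ of $\Sigma_i$ and within $C\rho^{7/8}E_p$ of $p+\Sigma_i$. Since $P_1\cap P_2=0$, this gives $|\xi|\lesssim\rho^{7/8}(E+|\xi|)+C_\rho E$. So $|\xi|\lesssim E$.
\end{proof}

Next we bound $W$ by its variation at $\ell+1$ independent points.

\begin{lem}\label{l:Loj}
Fix $t\in(0,1)$ and $\Lambda\ge1$, and let $j$ be large. Let $p_0,\dots,p_\ell\in Z(T)\cap B_2$ have mutual distances at most $\rho\le1$, each being at distance at least $t\rho$ from the affine span of the preceding ones. Suppose $I_{p_a}(\sigma)\le\Lambda E^2$ for all $\sigma\ge\rho$ and all $a$. Then
\[
W_{p_0}(\rho)\le C_t\delta^2,\qquad\text{where}\quad\delta^2=\rho^{3/4}E^2+\sum_a\rho^{-m-2}\int_{B_{10\rho}}|q^\perp|^2\,d\|T\| .
\]
The $a$-th integral is taken in the chart $\Phi_{p_a}$, and $C_t$ does not depend on $\Lambda$.
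\end{lem}

\begin{proof}
Put $A^2=\min(\Lambda,\rho^{-1/4})E^2$. Then $A\to0$ and $\rho A^2\le\delta^2$. Lemma \ref{l:energy} applies at each $p_a$, at scales comparable to $\rho$, with $b\lesssim A$. Comparing graphs as in the previous proof, we see that the $x$-components of the $p_a$ differ by $O(\rho A)$.

\textbf{Step 1. Change of chart.} Let $\Phi$ be one of the charts $\Phi_{p_a}$, and let $o$ satisfy $|o|\lesssim\rho$ and $\dist(o,\Gamma)\lesssim\rho A$. The radial field of the original coordinates centered at $\Phi(o)$ pulls back to $q-o+V$, where
\[
V(q)=D\Phi(q)^{-1}(\Phi(q)-\Phi(o))-(q-o).
\]
On $B_{10\rho}$, replacing $\Phi$ by $\Psi$ and $o$ by its projection on $\Gamma$ changes $V$ by $O(\rho^2A)$. The resulting field is $O(\rho^2)$, is $C\rho$-Lipschitz, and is tangent to each sheet. Its normal part is therefore $\lesssim\rho^2\sqrt\alpha+\rho w$. So $\rho^{-m-2}\int_{B_{10\rho}}|V^\perp|^2\,d\|T\|\lesssim\rho^2A^2$.

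Apply this in $\Phi_{p_a}$ with $o=0$, and in $\Phi_{p_0}$ with $o=\Phi_{p_0}^{-1}(p_a)$. In the chart $\Phi_{p_0}$, rescaled by $\rho$, we get $\int_{B_8}|(q-p_a)^\perp|^2\,d\|T\|\lesssim\delta^2$. A rotation of size $O_t(A)$ takes the span of the $p_a$ to $\Gamma$, and changes $w$ by $O_t(A)$. After this rotation,
\begin{equation}\label{e:sym}
\int_{B_8}\Big(|x^\perp|^2+\sum_{a=1}^\ell|e_a^\perp|^2\Big)d\|T\|\lesssim_t\delta^2 .
\end{equation}

\textbf{Step 2. Moving the mass away from $\Gamma$.} Let $\varphi\in C_c^\infty(B_2)$ be radial, nonincreasing, and equal to $1$ on $B_1$. Choose a smooth $\tilde\varphi(y,|x|)$ supported in $\{|y|<2,\ 1<|x|<2\}$ with $\int_0^\infty(\varphi-\tilde\varphi)(y,r)\,r\,dr=0$ for each $y$. For a small fixed $\epsilon$, define $\lambda(y,r)$ by
\[
\lambda^2r^2=r^2-2\epsilon\int_0^r(\varphi-\tilde\varphi)\,r'\,dr'.
\]
The diffeomorphism $(y,\lambda(y,|x|)x)$ preserves the sheets. Computing as in Lemma \ref{l:tame}(a), its Jacobian is $1-\epsilon(\varphi-\tilde\varphi)+O(|x^\perp|^2+\sum|e_a^\perp|^2)$. The image of $T$ has $\Dev\lesssim_tA^2$. So Lemma \ref{l:energy}(c) and \eqref{e:sym} give
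\[
\int\varphi\,d\|T\|\le\int\tilde\varphi\,d\|T\|+C_t\delta^2 .
\]

\textbf{Step 3. The graphs.} Over $\Omega=\{|y|<3,\ \frac12<|z|<3\}$, write each sheet of $T$ as a graph $u$ over a plane $\R^\ell\times P$. Choose $P$ to minimize $\|u\|:=\|u\|_{L^2(\Omega)}$. Then $\|u\|_{C^2}\lesssim_tA$, and $\|u\|\le2\|u-Bz\|$ for all linear maps $B$. By Lemma \ref{l:normal}(2), the Euclidean mean curvature of the graph is $O(\rho A)$. So on interior subsets $\|\nabla u\|_{L^2}\lesssim\|u\|+\delta$ and $\|\Delta u\|_{L^2}\lesssim_t\delta+A\|u\|$.

By \eqref{e:sym}, $\nabla_yu$ and $z\cdot\nabla_zu-u$ are $O_t(\delta)$ in $L^2(\Omega)$. Hence $\|u-|z|f(z/|z|)\|\lesssim_t\delta$ for some function $f$ on the circle, and then $\|f''+f\|_{H^{-2}}\lesssim_t\delta+A\|u\|$. So $u$ is within $C_t(\delta+A\|u\|)$ of a linear function of $z$, which forces $\|u\|\lesssim_t\delta$.

It follows that $\int\tilde\varphi\,d\|T\|\le\int\tilde\varphi\,d\|\bC\|+C_t\delta^2=\int\varphi\,d\|\bC\|+C_t\delta^2$. With Step 2, the excess of the mass ratio is at most $C_t\delta^2$ at some radius in $[1,2]$. We conclude by \eqref{e:mono} and the last estimate of Lemma \ref{l:HS}.
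\end{proof}

\begin{proof}[Proof of Proposition \ref{p:A}]
\textbf{Step 1. Extension.} The function $v_i$ lies in $L^2$ and solves the equation off $\Gamma$. So $\Delta v_i+h_i$ is an $H^{-2}_{\rm loc}$ distribution supported on $\Gamma$. It involves no normal derivatives of the Dirac mass, and is therefore invariant under rotations of $P_i$. Hence $v_i$ differs from its angular mean $\bar v_i$ by a $C^1$ function. By Lemma \ref{l:energy}(b) and \eqref{e:graph}, $\nabla_y\bar v_i$ and $\dist(\nabla_z\bar v_i,\mathcal K)$ are in $L^2_{\rm loc}$. As $\nabla_z\bar v_i$ has rank at most one, its distance from $\mathcal K$ is comparable to its norm. So $\nabla v_i$ is square integrable up to $\Gamma$. Since $\Gamma$ has zero capacity, it is removable.

\textbf{Step 2. Decay at most points.} A \emph{cell} is a triple $(Z',\rho,M)$ such that $Z'\subset Z(T)\cap B_2$ has diameter at most $\rho$, $W_p(10\rho)\le M$ on $Z'$, and $M\ge4C_t\rho^{3/4}E^2$. By Lemma \ref{l:HS}, $Z(T)\cap B_2$ is covered by boundedly many cells with $\rho=1$ and $M\lesssim_tE^2$. We stop at a cell if $M>\Lambda\rho^\beta E^2$. Otherwise we subdivide it as follows.

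Since neither the cell nor its ancestors were stopped, \eqref{e:ode2} gives $I_p(\sigma)\lesssim\Lambda E^2$ for $p\in Z'$ and $\sigma\ge\rho$. Choose $t'\ll t$, and let
\[
Z''=\{p\in Z':W_p(10t'\rho)>(1-t')M\}.
\]
By \eqref{e:mono}, $\rho^{-m-2}\int_{B_{10\rho}}|q^\perp|^2\lesssim t'M$ at points of $Z''$. If $Z''$ contained points as in Lemma \ref{l:Loj}, we would get $(1-t')M\le CC_tt'M+M/4$, which is false for small $t'$. So $Z''$ lies within $t\rho$ of an affine $(\ell-1)$-plane. Cover it by $Ct^{1-\ell}$ cells with parameters $(t\rho,M)$. Cover $Z'\setminus Z''$ by $Ct'^{-m-n}$ cells with parameters $(t'\rho,(1-t')M)$.

Give a cell the weight $\rho^s(M/\rho^\beta E^2)^a$. Choose $t$ with $Ct^{s+1-\ell}\le\frac14$, then $t'$, then $a$ large, then $\beta\in(0,1)$ small. The children of a cell then weigh no more in total than the cell. So the stopped cells satisfy $\sum\rho^s\lesssim\Lambda^{-a}$. Fix $\Lambda$ large. We obtain sets $Z_j^*$ with $\Haus^s_\infty(Z_j^*)\ge\varepsilon/2$ on which $W_p(\rho)\lesssim\Lambda\rho^\beta E^2$ for all $\rho\le1$. Let $Y\times\{0\}$ be the Hausdorff limit of their closures. Then $\Haus^s(Y)>0$.

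\textbf{Step 3. The constraints.} Let $p_j=(y_j,\xi_j)\in Z_j^*$ converge to $(y,0)$, with $\xi_j/E\to\xi$. By \eqref{e:ode2}, $I_{p_j}\lesssim_\Lambda E^2$ at all scales. In the chart $\Phi_{p_j}$ some tangent cone is a rotated copy of $\bC$. By the last bound it is $e^{A_j}\bC$, with $A_j$ skew and $|A_j|\lesssim_\Lambda E$. Let $A_j/E\to A$.

Apply \eqref{e:ode2} with $d$ defined from this cone, starting from the scales that produce it. The scaled $L^2$ distance of $T$ from the cone in $B_\rho$ is then $\lesssim_\Lambda\rho^{\beta/2}E$. Divide by $E$, use Lemma \ref{l:normal}(1), and let $j\to\infty$ and then $\rho\to0$. The first order Taylor polynomial of $v_i$ at $(y,0)$ must be the projection on $P_i^\perp$ of $\xi+(A-\frac12\theta_\infty(y))q$. This gives (a) and (b). Part (c) follows from Lemma \ref{l:HS}.
\end{proof}

\subsection{Proof of Proposition \ref{p:B}: the necks}

We work in the normal chart at the origin, with $\mu=o(E)$. It changes $d$ by a bounded factor and an error $o(E)$. Lemma \ref{l:energy} applies at scale $2$, with $b\lesssim E$ and with $b_h=o(E)$ for each fixed $h$. So over $B_6^\ell$ we have $\limsup E^{-2}\En(T^h)\lesssim1$, uniformly in $h$, and
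\begin{equation}\label{e:am2}
\En(T^h)\le\En(S)+o(E^2)\qquad\text{for $h$-tame competitors $S$ with }\Dev(S)=O(E^2).
\end{equation}
Put
\[
L=\log(1/E),\qquad\omega=E/\sqrt L .
\]

Orient each $P_i$. A \emph{type} is a triple $\iota=(i,i',\pm)$ with $i<i'$. Let $\mathbf V_\iota$ be the plane of conformal, respectively anticonformal, maps $P_i\to P_{i'}$. Let $\mathbf V=\bigoplus\mathbf V_\iota=\bigoplus_{i<i'}\mathrm{Hom}(P_i,P_{i'})$, with the Hilbert--Schmidt norm. Two distinct types \emph{conflict} if they share an index. Define the cone
\[
\mathcal N=\{c\in\mathbf V:\ |c_\iota|\,|c_{\iota'}|=0\text{ whenever $\iota$ and $\iota'$ conflict}\}.
\]
For $0\ne c\in\mathbf V_\iota$, the \emph{neck} $N_c$ is $\{z_{i'}=cz_i/|z_i|^2\}\subset P_i\oplus P_{i'}$. In suitable complex coordinates it is $\{zz'=a\}$, with $|c|^2=2|a|^2$. For $c\in\mathcal N$, let $N_c$ be the union of the necks $N_{c_\iota}$, $c_\iota\neq0$, and of the planes $P_i$ not involved in them. Its $i$-th end is the graph of $c^{(i)}z/|z|^2$, where $c^{(i)}:P_i\to P_i^\perp$ is formed from the blocks of $c$ and their transposes.

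Let $\Theta_i(y,r)$ be twice the mean of $u_i(y,z)\otimes z$ over the circle $|z|=r$. Average $\Theta_i/\omega$ with respect to $dr/r$ over $E^{1/(m+3)}<r<E^{1/(2m+6)}$, and let $c_j(y)\in\mathbf V$ consist of the resulting blocks $P_i\to P_{i'}$ with $i<i'$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:cj}
|c_j(y)|^2\lesssim E^{-2}\int|u|^2dz,\qquad|\nabla c_j(y)|^2\lesssim E^{-2}\int|\nabla_yu|^2dz,
\end{equation}
with integrals over this range of radii. So $c_j\to c$ weakly in $W^{1,2}(B_5^\ell)$ and almost everywhere.

Let $\nu_j$ be the projection on $\R^\ell$ of the measure $E^{-2}(\alpha+w^2)\|T\|\res\{|x|,|y|<6\}$. Call $y\in B_4^\ell$ \emph{$\Lambda$-good} if $\nu_j(B_\rho(y))\le\Lambda\rho^{\ell-1}$ for all $\rho\le1$.

\begin{lem}\label{l:slice}
Let the points $y_j$ be $\Lambda$-good, and suppose $c_j(y_j)\to\bar c$. Then $\bar c\in\mathcal N$ and:
\begin{enumerate}
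\item[(a)] $\omega^{-1/2}(T_j-(y_j,0))\to\R^\ell\times N_{\bar c}$.
\item[(b)] Over $y_j$, the chain $T_j$ is graphical for $|x|\ge C\sqrt\omega$. The function $\tilde u_i=u_i-\omega\bar c^{(i)}z/|z|^2$ satisfies $|\tilde u_i|+|z||\nabla\tilde u_i|=o(\omega/|z|)$, uniformly for $C\sqrt\omega\le|z|\le L^{-2}$.
\item[(c)] Over $y_j$, $\int_{C\sqrt\omega<|z|<3}(|\tilde u_i|^2+|z|^2|\nabla\tilde u_i|^2)\,dz=o(E^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Constants may depend on $\Lambda$ and $\bar c$. Let $\Omega_\rho=\{|y-y_j|<4\rho,\ \rho/4<|x|<4\rho\}$. On $\Omega_\rho$ the means of $\alpha$ and $w^2$ are $\lesssim E^2\rho^{-3}$. Let $r_0\ge\sqrt\omega$ be the least radius such that, for all $\rho\in[r_0,\frac18]$, $T$ consists in $\Omega_\rho$ of $Q$ graphs with $|u|/\rho+|\nabla u|\le\epsilon_0$. Here $\epsilon_0$ is small and fixed. By (F2), $r_0\lesssim E^{2/5}$.

Let $\phi(\rho)^2$ be the mean of $|u|^2$ over $\{|y-y_j|<\rho,\ \rho/2<|z|<\rho\}$, so that $\phi(\rho)\lesssim E\rho^{-3/2}$. Choose $\delta_j\to0$ so slowly that $u=o(E)$ in $C^1$ for $|z|\ge\delta_j$. Then choose $M=M_j\to\infty$ with $M^2\le L$ and $M^2\delta_j\to0$. Let $A\ge r_0^2$ be the least number such that
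\[
\phi(\rho)\le\psi(\rho):=A/\rho+ME\rho^{-1/2}\qquad\text{for }r_0\le\rho\le\tfrac18 .
\]
Then $\omega\le A\lesssim E^{1/2}$. By \eqref{e:graph}, the Poincar\'e inequality in $y$ and elliptic estimates, the scaled $C^2$ norm of $u$ on $\Omega_\rho$ is $\lesssim\psi(\rho)$ for $\rho\ge Cr_0$.

\textbf{Step 1. Intermediate scales.} Let $\sqrt A\ll\rho_j\ll1$. The functions $u_i((y_j,0)+\rho_j\,\cdot)/\psi(\rho_j)$ subconverge to a harmonic function $\hat u$. Since $M\to\infty$, \eqref{e:graph} shows that $\hat u$ is independent of $y$ and that $\nabla\hat u\in\mathcal K$. So each component of $\hat u$ is holomorphic or antiholomorphic on $P_i\setminus\{0\}$. As $|\hat u|\lesssim|z|^{-1}+|z|^{-1/2}$, each component is a multiple of $1/z$ or of $1/\bar z$. If $\rho_j\gg\rho_*:=(A/ME)^2$, then $|\hat u|\lesssim|z|^{-1/2}$, and so $\hat u=0$.

\textbf{Step 2. The core.} Since $E^2A^{-3/2}\to0$, the chains $A^{-1/2}(T_j-(y_j,0))$ subconverge to a Euclidean minimizer with $\alpha=0$. It has the form $\R^\ell\times N$. The surface $N$ has finitely many singular points, and $Q$ graphical ends on which $|u|\lesssim1/|z|$.

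Let $N'$ be a component of the regular part of $N$, replaced by its oriented double cover if necessary. It is parabolic, by quadratic area growth. By \eqref{e:alpha}, $z_0$ is constant on $N'$ and each $z_i$ is weakly conformal. The $z_i$ are also harmonic, so after reflections they are holomorphic. The products $z_iz_{i'}$, $i\ne i'$, are bounded, hence constant. For the same reason $N'$ is unbounded, so it contains an end, say the $i$-th. Up to finitely many points, $N'$ is then the curve $\{z_0=0,\ z_{i'}=a_{i'}/z_i\}$. At most one $a_{i'}$ is nonzero, since otherwise the curve would have an end far from every sheet. Thus $N=N_{\hat c}$ for some $\hat c\in\mathcal N$.

\textbf{Step 3. The coefficient is constant.} Let $\Theta_i(\rho)$ be the mean of $\Theta_i(y,r)$ over $|y-y_j|<\rho$ and $\rho/2<r<\rho$. Consider the range $\sqrt A\ll\rho\ll1$, $\rho\lesssim\rho_*$. There $\psi(\rho)\lesssim A/\rho$. By Step 1, $u_i=\Theta_i(\rho)z/|z|^2+o(A/\rho)$ in scaled $C^1$, and each block of $\Theta_i(\rho)$ is conformal or anticonformal up to $o(A)$.

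Suppose a block has size at least $\epsilon A$ at some scale in the range, with $\epsilon>0$ fixed. After a reflection, the corresponding component $u'$ of $u_i$ is close to $a/z$, whose differential is conformal and nonzero. So \eqref{e:graph} gives $|\bar\partial u'|^2+|\nabla_yu'|^2\lesssim\alpha$ at that scale. By Stokes' theorem, the mean of $\oint u'\,dz$ changes by $O(E\rho^{1/2})$ from one dyadic scale to the next. These changes sum to $O(A/M)=o(A)$, so the argument continues through the whole range. Matching with Step 2, we conclude that
\begin{equation}\label{e:const}
\Theta_i(\rho)=A(\hat c^{(i)}+o(1))\qquad\text{throughout the range.}
\end{equation}
Since $\rho_*\ge L^{-2}$, the range contains the radii used to define $c_j$. So $c_j(y_j)=(A/\omega)(\hat c+o(1))$.

\textbf{Step 4. The amplitude.} Suppose $A/\omega\to\infty$. Then $\hat c=0$. If $A=r_0^2$, this contradicts the minimality of $r_0$. Otherwise $\phi(\rho_j)=\psi(\rho_j)$ for some $\rho_j$, and $\rho_j\ge\sqrt A$ because $\phi(\rho)\lesssim\epsilon_0\rho$. The case $\rho_j\lesssim\sqrt A$ again contradicts $\hat c=0$. Also $\rho_j\lesssim1/M\to0$. So Step 1 applies at $\rho_j$, with a nonzero limit. Hence $\rho_j\lesssim\rho_*$, and \eqref{e:const} contradicts $\hat c=0$ once more.

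Therefore $A\lesssim\omega$, and (a) and (b) follow. In (c), the radii below $L^{-2}$ contribute $o(\omega^2L)$. The others contribute at most $C(\omega^2\log L+M^2E^2\delta_j)+o(E^2)$.
\end{proof}

For a segment $I\subset B_4^\ell$ parallel to an axis, let $\Lambda_j(I)$ be the least $\Lambda$ for which all its points are $\Lambda$-good. It is bounded by the maximal function of the projection of $\nu_j$ along that axis. By the weak $L^1$ estimate,
\begin{equation}\label{e:max}
\int\Lambda_j(I)^{1/2}\,dI\lesssim1 .
\end{equation}

\begin{lem}\label{l:lower}
The map $c$ takes values in $\mathcal N$ on $B_4^\ell$. For each coordinate cube $D\subset B_4^\ell$ and each $h$,
\[
\liminf_jE^{-2}\En(T^h;D)\ge\frac\pi2\int_D|\nabla c|^2 .
\]
\end{lem}

\begin{proof}
Let $I$ have direction $e_a$, and consider a subsequence along which $G_j(I)=\Lambda_j(I)^{1/2}+\int_I|\nabla c_j|^2$ is bounded. For almost every $I$ we then have $c_j\to c$ uniformly on $I$. By Lemma \ref{l:slice}, $c\in\mathcal N$ on $I$. Moreover, the average $\tilde\Theta_i$ of $\Theta_i/\omega$ with respect to $dr/r$ over $L\sqrt\omega<r<L^{-2}$ converges to $c^{(i)}$ on $I$. This interval of radii has logarithmic length $(\frac12-o(1))L$, and on it $|\nabla u|\le1/L$. Bessel's inequality on circles and Jensen's inequality give
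\[
\frac1{2E^2}\sum_i\int_I\int|\partial_au_i|^2\,dz\ge\Big(\frac\pi4-o(1)\Big)\sum_i\int_I|\partial_a\tilde\Theta_i|^2 .
\]
The lower limit of the right side is at least $\frac\pi2\int_I|\partial_ac|^2$. Where $|\nabla u|\le1/L$ we have $1-J_0\ge(\frac12-o(1))|\nabla_yu|^2$. Now add $\epsilon G_j(I)$ to the left side, integrate over $I$ using Fatou's lemma and \eqref{e:max}, sum over $a$, and let $\epsilon\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:B}: the limit map is minimizing}

Let $\eta:[0,\infty]\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty]$. For $\delta>0$ and $v\in\mathbf V$, put
\[
\lambda_\iota(v)=\eta(|v_\iota|/\delta)\prod_{\iota'\text{ conflicts with }\iota}\eta(|v_\iota|/|v_{\iota'}|),\qquad\Pi_\delta(v)=(\lambda_\iota^2v_\iota)_\iota .
\]
Since $|\nabla\lambda_\iota|\lesssim1/|v_\iota|$, the smooth maps $\Pi_\delta:\mathbf V\to\mathcal N$ are uniformly Lipschitz. As $\delta\to0$ they converge to a retraction onto $\mathcal N$.

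For a bounded smooth map $v:\Omega\to\mathbf V$ we define an $h$-tame chain $\mathbf N[v]$. Its slice over $y$ is obtained from $\bC_0$ by replacing $P_i+P_{i'}$ with the truncated and dilated neck $\lambda_\iota(v)\,N_{\omega v_\iota}^h$, for each type with $\lambda_\iota(v(y))>0$. The slices have energy $O_h(\omega^2)$, because the necks are complex curves. The normal speed of $\{zz'=a\}$ is $|\dot a|/|x|$. The integral of $|x|^{-2}$ over this curve, for $|z|,|z'|<h$, is $2\pi\log(h^2/|a|)$. So Lemma \ref{l:tame}(c) gives
\begin{equation}\label{e:rec}
\En(\mathbf N[v])\le\frac\pi2E^2\int|\nabla\Pi_\delta(v)|^2+o(E^2)\int(1+|\nabla v|^2),\qquad\Dev(\mathbf N[v])\lesssim E^2\int|v|^2+\En(\mathbf N[v]).
\end{equation}

\begin{lem}\label{l:edge}
Let $I$ be a segment for which $\Lambda_j(I)$, $\int_I|\nabla c_j|^2$ and $E^{-2}(\En+\Dev)(T^h|_I)$ are bounded, and on which $c_j\to c$ uniformly. Let $v:I\to\mathbf V$ be smooth. There are $h$-tame chains $S$ over $I\times[0,h]$ which join $T^h|_I$ to $\mathbf N[v]$, have $\Dev(S)=O(E^2)$, and satisfy
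\[
\En(S)\lesssim h\,\En(T^h|_I)+hE^2\int_I(|\nabla c_j|^2+|\nabla v|^2)+\frac{E^2}h\int_I(|c-v|^2+\delta^2)+o(E^2).
\]
The slice of $S$ over $\{y\}\times[0,h]$ depends only on $T^h_y$, $c_j(y)$ and $v(y)$.
\end{lem}

\begin{proof}
Suppose $|c_{j,\iota}(y)|>\delta/2$. By Lemma \ref{l:slice} and (F2), the slice $T^h_y$ has a component $\mathcal A_\iota(y)$ which is a smooth annulus close to the neck with parameter $\omega c_{j,\iota}(y)$. It depends smoothly on $y$. Its normal velocity $X$ is bounded, so $\int_I\int|X|^2\lesssim\En(T^h|_I)$. The energy of a slice is the sum of the nonnegative energies of these annuli and of the rest. We use three homotopies, each parametrized by $t\in[0,1]$ and then rescaled to length $h/3$. The bound on $\Dev$ follows at each stage from Lemmas \ref{l:tame} and \ref{l:slice}.

\textbf{Step 1. Removing the small part.} Dilate $\mathcal A_\iota(y)$ by $1-t+t\lambda_\iota(c_j(y))$, and the rest of the slice by $1-t$. The proof of Lemma \ref{l:tame}(a) is pointwise, so it applies. The region $|x|\le C\sqrt\omega$ has mass $\lesssim\omega+\En(T^h|_I)$ and contributes $o(E^2)$ to $\int w^2$. By Lemma \ref{l:slice}(c), the $i$-th graph contributes $\lesssim(|c^{(i)}(y)|^2+o(1))E^2$ in each slice. On the sheets that move we have $|c^{(i)}|\lesssim\delta$. So this homotopy satisfies the required estimate.

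\textbf{Step 2. Straightening the annuli.} We deform $\mathcal A=\mathcal A_\iota(y)$ to the truncated neck $\{zz'=a\}$ with parameter $\omega c_{j,\iota}(y)$. The intermediate annuli $\mathcal A_t$, with normal velocities $X_y,X_t$, will satisfy
\begin{equation}\label{e:straight}
\En(\mathcal A_t)\lesssim\En(\mathcal A)+o(E^2),\qquad\int|X_y|^2\lesssim\int|X|^2+E^2|\nabla c_j|^2,\qquad\int|X_t|^2=o(E^2).
\end{equation}
By Lemma \ref{l:tame}, the family $\lambda_\iota\mathcal A_t$ then satisfies the required estimate. It ends at $\mathbf N[c_j]$.

First contract linearly all coordinates other than $z,z'$. This does not increase area or $y$-velocity, and $\int|X_t|^2=o(E^2)$ by Lemma \ref{l:slice}. So we may assume $\mathcal A\subset\mathbb C^2$. Let $f=zz'$ on $\mathcal A$. For $|x|\le L^{-2}$, Lemma \ref{l:slice} shows that $z$ is a coordinate on $\mathcal A$ and that
\begin{equation}\label{e:f}
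|f-a|+|z|\,|\nabla_zf|=o(|a|).
\end{equation}
Choose $\chi(|z|)$ equal to $1$ for $|z|\le\omega^{1/8}$ and to $0$ for $|z|\ge\omega^{1/16}$, with $|z||\chi'|\lesssim1/L$. Let $f_t=(1-t)f+ta\,\zeta(\max(|z|,|z'|)/h)$. Define $\mathcal A_t$ as the image of $\mathcal A$ under
\[
z_t=z\,(f_t/f)^{\chi},\qquad z_t'=z'\,(f_t/f)^{1-\chi}.
\]
On each of the two ends this means linear interpolation of the graphs, which makes sense also where $f=0$. By \eqref{e:f} the map is uniformly bi-Lipschitz. In the coordinates $(z,f)$ the normal speed of a moving graph is comparable to $|\dot f|/|x|$. So \eqref{e:f} gives $|X_y|\lesssim|X|+|\partial_ya|/|x|$ and $|X_t|\lesssim|f-f_1|/|x|$, and on the ends these bounds are immediate. They imply the last two estimates in \eqref{e:straight}.

For the first estimate, orient $\mathcal A_t$ so that both ends have the complex orientation. Its tangent planes are almost complex. Since the K\"ahler form is closed, $\En(\mathcal A_t)$ is comparable to $\int_{\mathcal A_t}|dz\wedge dz'|^2$. For $|x|\le h/2$ we have
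\[
dz_t\wedge dz_t'=\frac{dz_t}{z_t}\wedge df_t=(1-t)\big(dz\wedge dz'+\log(f_t/f)\,d\chi\wedge df\big),
\]
while the truncation costs $O_h(\omega^2)$. Since $\log(f_t/f)=o(1)$ on $\spt d\chi$, it suffices to prove
\begin{equation}\label{e:cauchy}
\int_{\omega^{1/8}<|z|<1}\frac{|\nabla_zf|^2}{|z|^2}\lesssim L^2\En(\mathcal A)+\omega^2 .
\end{equation}
On $|z|\ge r_1:=C\sqrt\omega$ write $z'=u_1+u_2$, where $u_1$ is the Cauchy transform of the restriction of $\bar\partial z'$ to this region. Then $\|u_1\|^2_{W^{1,2}(B_1)}\lesssim\En(\mathcal A)$. So the mean of $|u_1|^2$ on each circle of radius in $[r_1,1]$ is $\lesssim L\En(\mathcal A)$, and $zu_1$ satisfies \eqref{e:cauchy}. The function $u_2$ is holomorphic and vanishes at infinity. The mean of $|u_2|^2$ on $|z|=2r_1$ is $\lesssim\omega+L\En(\mathcal A)$. Hence $|\nabla(zu_2)|^2\lesssim(\omega+L\En(\mathcal A))\,\omega^2|z|^{-4}$, and $zu_2$ satisfies \eqref{e:cauchy} as well.

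\textbf{Step 3. Changing the parameter.} Finally use $\mathbf N[(1-t)c_j+tv]$ and \eqref{e:rec}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:B}]
\textbf{Step 1. Minimality of $c$.} Let $v_0\in W^{1,2}(B_4^\ell;\mathcal N)$ agree with $c$ outside a small ball, and let $v$ run through a sequence of mollifications of $v_0$. Take a cube $D\Subset B_4^\ell$ containing that ball in its interior, and divide $\partial D$ into cubes of side $h$. Average over small translations of $D$, and use \eqref{e:max} and Fatou's lemma. We find a translation and a subsequence for which Lemma \ref{l:edge} applies to every edge, $v\to c$ in $W^{1,2}$ on every face, and for each $k$
\[
\sum_{\dim\sigma=k}\Big(E^{-2}(\En+\Dev)(T^h|_\sigma)+\int_\sigma(|\nabla c_j|^2+|\nabla c|^2)\Big)\le Ch^{k+1-\ell},
\]
with $C$ independent of $h$.

We build a tame chain over $\partial D\times[0,h]$ joining $T^h|_{\partial D}$ to $\mathbf N[v]|_{\partial D}$. Over the prisms on edges we use Lemma \ref{l:edge}. Over the prisms on faces of dimension $2,\dots,\ell-1$ we use Lemma \ref{l:tame}(b), in order of increasing dimension. If $\ell=1$, we apply the homotopy of Lemma \ref{l:edge} to the two slices over $\partial D$. The result has $\Dev=O(E^2)$, and its energy divided by $E^2$ is at most
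\[
Ch+C_h\big(\delta^2+\sup|c-v|^2\big)+o(1),
\]
where the supremum is over the $1$-skeleton.

Map this collar by a uniformly bi-Lipschitz map onto $D\setminus D'$, where $D'$ is the concentric cube at distance $h$ from $\partial D$. Over $D'$ use $\mathbf N[v]$, rescaled in $y$. This is a competitor in \eqref{e:am2}. Apply \eqref{e:rec} and Lemma \ref{l:lower}. Let $j\to\infty$, then $v\to v_0$, then $\delta\to0$; note that $\Pi_\delta(v_0)\to v_0$ in $W^{1,2}$. We get $\int_D|\nabla c|^2\le\int_D|\nabla v_0|^2+Ch$. Letting $h\to0$, we see that $c$ locally minimizes the Dirichlet energy among maps into $\mathcal N$.

\textbf{Step 2. Vanishing of $c$.} By \eqref{e:cj} and Proposition \ref{p:A}(c), $\int_{B_\rho(y)}|c|^2\lesssim\rho^{\ell+2}$ for all $y\in Y$. Since $\Haus^s(Y)>0$ and $s>\ell-1$, Lemma \ref{l:freq} gives $c\equiv0$ on $B_4^\ell$.

\textbf{Step 3. No concentration.} Let $F_j(y)=E^{-2}\int_{T_y}\zeta(|x|)\,d^2$. Test stationarity with $\psi(y)\zeta(|x|)\,d^2e_a$. Since $\zeta d^2$ does not depend on $y$,
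\[
\Big|\int\partial_a\psi\,\zeta d^2\,d\|T\|\Big|\lesssim\int|\nabla\psi|\,d^2(\kappa+\sqrt\alpha)\,d\|T\|+\int|\psi|(d^2+d\sqrt\alpha)\,d\|T\|,
\]
with integrals over $|x|\le1$. As $d\to0$ uniformly on $\spt T$, this says that $\nabla F_j=\dv X_j+X_j'$ for measures with $|X_j|\to0$ and $|X'_j|$ bounded. By Lemma \ref{l:const}, $F_j$ converges in $L^1_{\rm loc}(B_4^\ell)$, and we may assume also almost everywhere.

For almost every $y$ there is a subsequence along which $y$ is $\Lambda$-good for some $\Lambda$, $\En(T^2_y)=O(E^2)$, and $c_j(y)\to0$. Along it, the part of $T_y$ in $|x|\le C\sqrt\omega$ has area $O(\omega)$, and $F_j(y)\to0$ by Lemma \ref{l:slice}(c). So $F_j\to0$ in $L^1_{\rm loc}$. Finally, $\int d^2(1-J_0)\,d\|T\|=o(E^2)$, and the region $|x|\ge\frac12$ contributes $o(E^2)$ because the $v_i$ vanish.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

Let $g_0$ be a smooth metric on a closed coordinate ball $\bar U\subset\R^{m+n}$, and fix $s\in(\ell-1,\ell)$. Let $\mathcal F$ be a set of $5(m+n)$ vectors whose coordinates are all algebraically independent. For integers $k\ge12$ and $\lambda\ge2$, and for $0<\epsilon\le1$, put
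\begin{equation}\label{e:metric}
f(p)=\sum_{\nu\ge0}\lambda^{-\nu k}\sum_{\eta\in\mathcal F}\cos(\lambda^\nu\eta\cdot p),\qquad g=e^{2\epsilon f}g_0 .
\end{equation}
Then $g\in C^{k-1}$. The linear maps $O$ with $O^*g(p)=\eu$ for some $p$ lie in a compact set $\mathcal O$ of invertible matrices, which is independent of $k,\lambda,\epsilon$.

Our first lemma says that this perturbation violates condition (b) of Proposition \ref{p:A}.

\begin{lem}\label{l:lac}
If $k$ is large, and $\lambda$ is large depending on $k$, the following holds. Let $O\in\mathcal O$, $\sigma>0$, $\tau\ne0$, and
\[
F(q)=\sum_{\nu\ge0}\lambda^{-\nu k}\sum_{\eta\in\mathcal F}\cos(\sigma\lambda^\nu\eta\cdot Oq+\phi_{\nu,\eta})
\]
with arbitrary phases. Suppose that $\Delta v_i-\tau\nabla_{P_i^\perp}F$ is smooth on $\Sigma_i\cap B_3$ for $i=1,2$. Let $e\in P_1$ and $e'\in P_2$ be unit vectors, and let $\theta_0$ be smooth. Then the zero set in $\Gamma\cap B_3$ of $\vartheta=\partial_ev_1\cdot e'+\partial_{e'}v_2\cdot e+\theta_0$ has $\Haus^s$-measure zero.
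\end{lem}

\begin{proof}
By the Marstrand--Mattila slicing theorem \cite[Theorem 10.10]{Ma}, a compact subset of $\R^\ell$ of positive $\Haus^s$-measure meets some line in a set of dimension at least $s-\ell+1$. So we restrict $\vartheta$ to a line with unit direction $e''$. By rescaling, we may take $\sigma=1$.

Let $\eta^i$ be the projection of $O^T\eta$ on $\Sigma_i$, and let $\beta_\eta=\eta\cdot Oe''$. Solving the Poisson equations term by term, we find that, up to a smooth function,
\[
\vartheta(t)=\tau\sum_\nu\lambda^{-\nu k}\sum_{\beta_\eta\ne0}b_\eta\cos(\lambda^\nu\beta_\eta t+\phi'_{\nu,\eta}),\qquad b_\eta=(\eta\cdot Oe)(\eta\cdot Oe')\big(|\eta^1|^{-2}+|\eta^2|^{-2}\big).
\]
Some $\eta$ has $\beta_\eta\ne0$, $b_\eta\ne0$, and $|\beta_\eta|\ne|\beta_{\eta'}|$ for all $\eta'\ne\eta$. Indeed, the first two conditions exclude fewer than $3(m+n)$ vectors. If the third excluded $2(m+n)$ vectors, then $m+n$ linearly independent vectors $\eta\pm\eta'$ would be orthogonal to $Oe''$.

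Put $k'=k-3$ and $M=10(m+n)$. Up to a smooth function, $\vartheta'''=\tau\sum\lambda^{-\nu k'}\psi_\nu(\lambda^\nu t)$, where $\psi_\nu$ is a nonzero trigonometric sum with amplitudes $b_\eta\beta_\eta^3$. Since $|\eta^i|\ge|\beta_\eta|$, these amplitudes extend continuously by zero to $\beta_\eta=0$. So the $\psi_\nu$ lie in a compact family of nonzero functions, independent of $\lambda$ and of the line. Each has at most $M$ frequencies, all nonzero. By Vandermonde's determinant and compactness,
\[
\sum_{N=k'+1}^{k'+M}|\psi_\nu^{(N)}|\ge c(k)>0\quad\text{everywhere}.
\]

Rescale an interval of length $\lambda^{-\nu}$ to unit length, and multiply $\vartheta'''$ by $\lambda^{\nu k'}/\tau$. The terms of index larger than $\nu$ are $O(\lambda^{-k'})$. The terms of smaller index, and the smooth part, have derivatives of orders $k'+1,\dots,k'+M+1$ of size $O_k(1/\lambda)$, once $\nu$ is large. So the interval splits into $C(k)$ pieces, on each of which one derivative of order $N\le k'+M$ of the partial sum is bounded away from zero. There the partial sum is $O(\lambda^{-k'})$ only on $C(k)$ intervals of length at most $C(k)\lambda^{-k'/N}$.

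Thus the zeros of $\vartheta'''$ meet at most $C(k)\lambda^{M/(k'+M)}$ of the $\lambda$ equal subintervals. Their dimension is at most $M/(k'+M)+\log C(k)/\log\lambda$. This is less than $s-\ell+1$ for suitable $k$ and $\lambda$. By Rolle's theorem, all but countably many zeros of $\vartheta$ are zeros of $\vartheta'''$.
\end{proof}

Fix such $k$ and $\lambda$, and let $T$ be $g$-minimizing in $U$. We work in a compact subset of $U$, where the mass ratios are bounded. Fix $N\ge5$, and put $\gamma=1/(2N)$ and $R=2\cdot10^4$. For a polynomial map $\Phi$ of degree at most $N$ on $B_R$ and $r>0$, let $g_\Phi=r^{-2}\Phi^*g$ and $T_\Phi=\Phi^{-1}(T)$. We call $(\Phi,r,E)$ \emph{admissible} if
\[
\|g_\Phi-\eu\|_{C^{10}}+r^{-1}\|D^2\Phi\|_{C^0}\le E^\gamma,\qquad r^k\le E,\qquad\Res(g_\Phi)\le E,\qquad\int_{B_R}d^2\,d\|T_\Phi\|\le E^2 .
\]
For $|y|\le2$ and small $t$, the \emph{restriction} of $\Phi$ is $\Phi'(q)=\Phi((y,0)+tAq)$, with scale $tr$. Here $A$ is the sheet preserving linear map of Step 1 of Lemma \ref{l:normal} at the point $y$, so that $g_{\Phi'}(0)=\eu+O(|\theta(y)|)$. For $\Phi'$ the first quantity above is $\lesssim tE^\gamma+E$, the residual is $\lesssim E$, and the integral is $\lesssim t^{-m-2}E^2$. Since $m\ge3$, for $E$ and $t$ below fixed thresholds
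\begin{equation}\label{e:restrict}
(\Phi',tr,t^{-m}E)\text{ is admissible.}
\end{equation}
Where the singular set is large we can do much better.

\begin{lem}\label{l:decay}
For every sufficiently small $t$ and every $\varepsilon>0$ there is $E_0>0$ with the following property. Let $(\Phi,r,E)$ be admissible, with $E\le E_0$ and $\Haus^s_\infty(Z(T_\Phi)\cap B_1)\ge\varepsilon$. Then for each $y\in\bar B_1^\ell$ there is an admissible triple $(\Phi',tr,t^{N-1}E)$ with $\Phi(B_{t/2}(y,0))\subset\Phi'(B_1)$ and $\Phi'(B_R)\subset\Phi(B_3)$.
\end{lem}

\begin{proof}
Suppose not, and take counterexamples with $E_j\to0$ and $y_j\to y$. They satisfy Assumption \ref{a:1}. Write $\Phi_j(q)=p_j+r_jO_j(q+V_j(q))$, with $O_j\to O$ in $\mathcal O$ and $V_j=O(E^\gamma)$.

\textbf{Step 1. The limit equation.} Choose $\nu_j$ with $\lambda^{\nu_j}r_j\to\sigma\in[1,\lambda]$. Subtract from $f(p_j+r_jO_j\,\cdot)$ the Taylor polynomial of degree $k$ of its terms with $\nu<\nu_j$, and divide by $r_j^k$. The remainder of the $\nu$-th of these terms is $O(\lambda^\nu r_j)$, with all its derivatives. So the quotients converge in $C^{10}$ to the sum of a smooth function and $\sigma^{-k}F$, with $F$ as in Lemma \ref{l:lac}. Call this limit $F_\infty$. Taylor expansion of the remaining factors gives
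\[
g_{\Phi_j}=G_j+2\epsilon r_j^kF_\infty\,\eu+o(E)\qquad\text{in }C^5,
\]
where $G_j=\eu+O(E^\gamma)$ is a polynomial of degree bounded in terms of $N$ and $k$.

The quantities $H_i$ and $\theta$ are analytic functions of the $1$-jet of the metric. Expanding them to order $2/\gamma$, we see that for $G_j$ they are polynomials of bounded degree, up to $O(E^2)$. By the conformal transformation law for the mean curvature, $h_i+m\epsilon\tau\nabla_{P_i^\perp}F_\infty$ and $\theta_\infty$ are polynomials of bounded degree, where $\tau=\lim r_j^k/E_j$. Moreover, $H_i/E$ and $\theta/E$ converge in $C^3$.

If $\tau\ne0$, Lemma \ref{l:lac} contradicts Proposition \ref{p:A}(b). So $r_j^k=o(E)$. Then the $v_i$ are real analytic, with interior bounds that do not depend on $t$ or $\varepsilon$. Conditions (a) and (b) of Proposition \ref{p:A} are linear equations between analytic functions. As $\Haus^s(Y)>0$, they hold on all of $\Gamma\cap B_R$.

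\textbf{Step 2. Correcting the model.} The vector $\xi(y)$ in (a) is unique and depends analytically on $y$. Put
\[
V(y,x)=\xi(y)+\sum_i\big(v_i(y,z_i)-v_i(y,0)\big).
\]
On $\Sigma_i$ the normal part of $V$ is $v_i$. So in the charts $\Phi_j\circ(\mathrm{id}+E_jV)$, on $B_{R/2}$, the limits of the normalized graphs vanish. The residual in these charts is $o(E)$, by $\Delta v_i+h_i=0$ and (b). Proposition \ref{p:B} gives $\int_{B_2}d^2=o(E^2)$ in these charts.

Let $V^N$ be the Taylor polynomial of degree $N$ of $V$ at $(y,0)$. Let $\Phi_j'$ be the restriction, at $y_j$ and with factor $t$, of the polynomial map $\Phi_j+r_jE_jO_jV^N$. After rescaling by $t$, this polynomial chart differs from the previous one by $(Ct^N+o(1))E$ in $C^5$, with $C$ independent of $t$ and $\varepsilon$. So its residual and its $L^2$ distance are at most $t^{N-1}E$, if $t$ is small and $j$ is large. Also $C(tE^\gamma+E)\le(t^{N-1}E)^\gamma$ and $(tr_j)^k=o(E)$. Thus $(\Phi'_j,tr_j,t^{N-1}E_j)$ is admissible, a contradiction.
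\end{proof}

\begin{lem}\label{l:dim}
Every minimizer $T$ in $U$ for the metric \eqref{e:metric} has $\dim_{\Haus}\Sing T\le s$.
\end{lem}

\begin{proof}
By (F3) it suffices to treat $Z(T)$, for each $Q$. Let $a>0$ be small and put $s'=s+(m+k)a$. Choose $N$ with $(N-1)a\ge\ell$, then $t$ small, then $\varepsilon$ small, then $E_0$. Give a triple the weight $r^{s+ma}E^a$. Starting from an admissible triple with $E\le E_0$, we cover $Z(T)\cap\Phi(B_1)$ by iterating two rules. Recall from Lemma \ref{l:HS} that $Z(T_\Phi)\cap B_1$ lies within $CE$ of $\Gamma$.

If $\Haus^s_\infty(Z(T_\Phi)\cap B_1)\ge\varepsilon$, we use $Ct^{-\ell}$ triples given by Lemma \ref{l:decay}. The total weight is multiplied by at most $Ct^s\le\frac12$.

Otherwise we cover $Z(T_\Phi)\cap B_1$ by subsets of diameters at most $t_b/4$, with $\sum t_b^s\le C\varepsilon\le\frac12$. To each we assign the parameters $(t_br,t_b^{-m}E)$. The total weight is multiplied by $\sum t_b^s\le\frac12$. If $t_b^{-m}E>E_0$, we call the subset terminal and do not subdivide it further. If not, then $t_b\gg E$, and the subset is covered by an admissible triple as in \eqref{e:restrict}.

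Let $(\Phi,r,E)$ be the initial triple. The scales $\rho$ of the terminal sets satisfy $\sum\rho^{s'}\le r^{s'}(E/E_0)^a$. Since admissibility includes $r^k\le E$, the scales of the triples of generation $\nu$ satisfy $\sum\rho^{s'}\le2^{-\nu}r^{s+ma}E^a$. Therefore
\begin{equation}\label{e:content}
\Haus^{s'}_\infty\big(Z(T)\cap\Phi(B_1)\big)\lesssim r^{s'}(E/E_0)^a .
\end{equation}

Suppose $\Haus^{s'}(Z(T))>0$. Then there are $p\in Z(T)$ and $r_j\to0$ with $\Haus^{s'}_\infty(Z(T)\cap B_{r_j}(p))\ge cr_j^{s'}$, where the balls are taken in the norm $g(p)$. In a tangent cone along this sequence, the points of density $Q$ form a linear subspace along which the cone is invariant. This subspace has positive $\Haus^{s'}$-measure, so its dimension is at least $\ell$. By (F3) the cone is a copy of $\bC$. So there are affine admissible triples $(\Phi_j,r_j,E_j)$ centered at $p$ with $E_j\to0$. This contradicts \eqref{e:content}. Finally let $a\to0$.
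\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Fix a coordinate ball $U$ with closure inside a chart, a closed ball $U'\subset U$, a rational $s'>m-3$ and an integer $\Lambda\ge1$. Let $\mathcal G(U,U',s',\Lambda)$ be the set of $C^{10}$ metrics on $\mathcal M$ for which every minimizer $T$ in $U$ of mass at most $\Lambda$ satisfies
\[
\Haus^{s'}_\infty(\Sing T\cap U')<1/\Lambda .
\]
This set is open in $C^{10}$, by (F2) and the upper semicontinuity of the content.

Let $g_0$ be smooth, and choose $s\in(\ell-1,\min(s',\ell))$. Take $k$ as large as we like, and $\lambda$ as in Lemma \ref{l:lac}. Let $\chi$ be a cutoff supported in the chart and equal to $1$ on $\bar U$. By Lemma \ref{l:dim}, $e^{2\epsilon\chi f}g_0$ belongs to $\mathcal G(U,U',s',\Lambda)$. By openness, so does the smooth metric obtained by replacing $f$ with a sufficiently long partial sum. For small $\epsilon$ this metric is as close to $g_0$ in $C^{k-1}$ as we wish, and it is conformal to $g_0$. So the smooth metrics in $\mathcal G(U,U',s',\Lambda)$ form an open dense set in the $C^\infty$ topology, both among all metrics and in each conformal class.

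Let $\mathcal G$ be the intersection of these sets over $s'$, $\Lambda$ and a countable family of pairs $(U,U')$ containing arbitrarily small ones around every point. Then (1) holds. For $g\in\mathcal G$, every local minimizer has $\Haus^{s'}(\Sing T)=0$ for all $s'>m-3$, which is (2).
\end{proof}

\section{Optimality of the main theorem}\label{s:opt}

Some restriction on the metric is necessary. By \eqref{e:alpha}, the cone $\bC$ minimizes Euclidean area, and its singular set has dimension $m-2$. That the generic bound cannot be improved follows from a theorem of Liu. Its examples are modelled on the product of $\R^{m-3}$ with the cone over the Veronese surface $\mathbb{RP}^2\subset S^4$.

\begin{thm}[{\cite{Liu2}}]\label{t:Liu}
Let $m\ge3$, $n\ge2$, and let $\tau\in H_m(\mathcal M,\mathbb Z_2)$ be a nonzero class with a smooth embedded representative. There is a nonempty open set of smooth metrics for which every minimizer in $\tau$ has singular set of dimension at least $m-3$.
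\end{thm}

\begin{proof}[Proof of Theorem \ref{t:dim}]
The number $m-3$ has the stated property by Theorem \ref{t:1}. No smaller number has it, because every residual set meets the open set of Theorem \ref{t:Liu}.
\end{proof}

\begin{remark}
For generic metrics in Liu's open set, the dimension of the singular set is exactly $m-3$. For $n=2$ this agrees with the topological bound $m-n-1$ of \cite{Ca}. For $n\ge3$ it exceeds it.
\end{remark}

\begin{remark}
The coefficients mod $2$ enter through (F2), which excludes higher multiplicity, and through the orthogonality in (F3). An integral version of Theorem \ref{t:1} would also have to deal with branch points, which the present argument does not reach.
\end{remark}

\appendix
\section{Two analytic lemmas}

Both lemmas are known in essence; see \cite{Alm,GS} and \cite{Al86}.

\begin{lem}\label{l:freq}
Let $\mathcal N\subset\mathbf V$ be a closed cone which is a Lipschitz retract, and let $\Omega\subset\R^\ell$ be open and connected. Let $c\in W^{1,2}(\Omega;\mathcal N)$ be locally energy minimizing and not identically zero. Then the set of points $y$ with $\int_{B_\rho(y)}|c|^2=O(\rho^{\ell+2})$ has dimension at most $\ell-1$.
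\end{lem}

\begin{proof}
The variations $(1+t\psi)c$ and $c\circ(\mathrm{id}+tX)$ are allowed. Put $H(\rho)=\rho^{1-\ell}\int_{\partial B_\rho(y)}|c|^2$. Almgren's computation shows that the frequency
\[
\mathfrak n(y,\rho)=\frac{\rho^{2-\ell}\int_{B_\rho(y)}|\nabla c|^2}{H(\rho)}=\frac{\rho H'(\rho)}{2H(\rho)}
\]
is nondecreasing, and is constant only if $c$ is homogeneous about $y$. In particular $c$ vanishes on no open set. The set in the statement is contained in $\{\mathfrak n(\cdot,0+)\ge1\}$.

Linear interpolation followed by the retraction shows that bounded sequences of minimizers subconverge strongly to minimizers. So normalized blow-ups are nonzero homogeneous minimizers, and $\mathfrak n(\cdot,0+)$ is upper semicontinuous along them. Suppose $\{\mathfrak n\ge1\}$ has positive $\Haus^s$-measure for some $s>\ell-1$. This property passes to a blow-up at a density point. As long as the space of translation invariance has dimension at most $\ell-1$, we can choose the next density point outside it and gain one direction. We end with a nonzero constant map, whose frequency is zero everywhere. This is a contradiction.
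\end{proof}

\begin{lem}\label{l:const}
Let $F_j\ge0$ be bounded in $L^1(\Omega)$. Suppose $\nabla F_j=\dv X_j+X_j'$, where the measures $X_j$ tend to zero in mass and the measures $X_j'$ have bounded mass. Then a subsequence of $F_j$ converges in $L^1_{\rm loc}$.
\end{lem}

\begin{proof}
After multiplying by a cutoff we may assume compact supports. Then $F_j=\Delta^{-1}\dv X_j'+\Delta^{-1}\dv\dv X_j$. The first term subconverges in $L^1_{\rm loc}$ to some $F$. The second tends to zero as a distribution. It also tends to zero in measure, by the Calder\'on--Zygmund weak type estimate applied to mollifications. So $F_j\to F$ in measure and as distributions. Since $F_j\ge0$, Scheff\'e's lemma gives convergence in $L^1_{\rm loc}$.
\end{proof}

\end{document}
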